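\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bfC}{{\mathbb C}}
\newcommand{\bfR}{{\mathbb R}}
\newcommand{\bfZ}{{\mathbb Z}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\e}{\varepsilon}
\newcommand{\Trop}{\operatorname{Trop}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Special Lagrangian cones in toric Calabi-Yau cones]{Special Lagrangian cones of large genus and tropical hypersurfaces in toric Calabi-Yau cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every toric Calabi-Yau cone of complex dimension three contains special Lagrangian cones whose links are embedded surfaces of every sufficiently large genus $g$. In complex dimension $n+1\ge 3$ we obtain embedded links diffeomorphic to $\Sigma_g\times T^{n-2}$. We also show, in all these dimensions, that the tropical hypersurface of any rational polytope in general position is a limit of moment images of closed immersed special Legendrian submanifolds without continuous symmetry. The proofs use no explicit knowledge of the Sasaki-Einstein metric. They rest on the construction of a smooth special Lagrangian submanifold with free boundary over an arbitrary convex polytope.
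\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a compact Sasaki-Einstein manifold of dimension $2n+1\geq 5$ whose cone $C(N)$ carries a parallel holomorphic $(n+1)$-form $\Omega$. A Legendrian immersion $L\to N$ is called special Legendrian if $\mathrm{Im}\,\Omega$ vanishes on the cone $C(L)$. Then $C(L)$ is a special Lagrangian cone in the sense of Harvey and Lawson \cite{HL}, and $L$ is called its link. These cones are the local models for singularities of special Lagrangian submanifolds \cite{Joyce}, so it is a basic problem to know which links occur in a given $N$.

When $C(N)$ is $\bfC^3-\{0\}$, links of higher genus were first found by Haskins and Kapouleas \cite{HK}, who obtained immersed surfaces of every odd genus and of genus $4$. See \cite{HK2} for their gluing constructions in higher dimensional Euclidean spaces. Recently Heller, Pedit and Ouyang \cite{HPO} obtained embedded links in $S^5$ of genus $(k-1)(k-2)/2$ for large $k$. Immersed examples in the conifold come from minimal Lagrangian surfaces in $S^2\times S^2$ \cite{CU}. In all these cases $N$ is homogeneous.

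A much larger supply of Sasaki-Einstein manifolds is given by toric diagrams of height $1$ \cite{FOW}, \cite{CFO}. We call their cones \emph{toric Calabi-Yau cones}. Their metrics are in general not explicit. Futaki, Hattori and Yamamoto \cite{FHY} proposed to carry over the Euclidean theory of special Lagrangians and self-similar solutions to these cones, and constructed special Lagrangians invariant under an $n$-dimensional torus. Moriyama \cite{Moriyama} and Yamamoto \cite{Yamamoto} obtained further examples from the real locus. Surfaces of every positive genus appear in \cite{Yamamoto}, but the cone has to be changed with the genus.

Our aim is to show that each single toric Calabi-Yau cone contains special Lagrangian cones of unbounded topological complexity. Let $\Sigma_g$ be the closed orientable surface of genus $g$.

\begin{theorem}\label{genus}
Let $C(N)$ be a toric Calabi-Yau cone of complex dimension $n+1\geq3$. There is an integer $g_0$ such that, for every $g\geq g_0$, $N$ contains an embedded special Legendrian submanifold diffeomorphic to $\Sigma_g\times T^{n-2}$. In particular, if $\dim N=5$ then $N$ contains embedded special Legendrian surfaces of all but finitely many genera.
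\end{theorem}

For $n\geq 3$ these links are invariant under $T^{n-2}$. Our second result produces links without continuous symmetry in every dimension. Let $T_0$ be the $n$-dimensional subtorus preserving $\Omega$, and $\mu:N\to\ft_0^*$ its moment map. The image $\Delta=\mu(N)$ is a convex polytope with $0$ in its interior. For a face $F$ of a convex polytope $Q\subset\ft_0$, let $F^\vee\subset\ft_0^*$ be its normal cone, that is, the set of linear functions which attain their maximum over $Q$ at every point of $F$.

\begin{definition}\label{general}
The tropical hypersurface of $Q$ is $\Trop(Q)=\bigcup_{\dim F\geq1}F^\vee$. We say that $Q$ is in general position if the linear span of each $F^\vee$ is transverse to the affine span of each face of $\Delta$.
\end{definition}

\noindent
Disjoint subspaces count as transverse. Since the affine span of a proper face of $\Delta$ misses $0$, any rational polytope is put in general position by a rational linear map arbitrarily close to the identity.

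\begin{theorem}\label{tropical}
Let $C(N)$ be as in Theorem \ref{genus}, and let $Q\subset\ft_0$ be an $n$-dimensional rational polytope in general position. For every large integer $k$ there are a closed connected manifold $L_k$ and a special Legendrian immersion $f_k:L_k\to N$ such that
\begin{enumerate}
\item $\mu(f_k(L_k))$ converges to $\Trop(Q)\cap\Delta$ in the Hausdorff distance;
\item $b_1(L_k)\geq ck^n$ with $c>0$ independent of $k$;
\item no nontrivial one-parameter group of holomorphic isometries of $C(N)$ preserves the cone over $f_k(L_k)$.
\end{enumerate}
\end{theorem}

The number $g_0$ is not effective, and embeddedness is not claimed in Theorem \ref{tropical}. Theorem \ref{genus} also gives compact Lagrangian self-shrinkers, in the sense of \cite{FHY}, of type $\Sigma_g\times T^{n-1}$ in any fixed quasi-regular toric Calabi-Yau cone (Corollary \ref{shrinker}).

The idea of lifting tropical varieties to Lagrangian submanifolds is due to Matessi \cite{Matessi} and Mikhalkin \cite{Mikhalkin}. Our local models are special Lagrangians in flat space lying over convex polytopes (Theorem \ref{model}). For a triangle the model is the gradient graph of the Ronkin function of a line, which solves a Monge-Amp\`ere equation \cite{PR}. For a simplex it is one half of the special Lagrangian pair of pants of Y.~Li \cite{Li}. We take from \cite{Li} the equation and the strategy of proving smoothness at the vertices by doubling and Allard's theorem, and we give a self-contained treatment which applies to every polytope. Special Lagrangians near tropical curves in flat space were constructed by Chiu, Li and Lin \cite{CLL}.

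What makes the gluing possible for an unknown metric is the real structure. Our approximate solutions have curvature of order $\e^{-1}$, and each of their points is within distance $O(\e)$ of a fixed point of an anti-holomorphic symmetry. Symmetric deformations are given by functions vanishing at these fixed points, and on such functions the linearized operator is uniformly invertible.

The plan of the paper is the following. Section 2 collects facts on toric cones. In section 3 we construct the models, and in section 4 we transplant them to $N$. Section 5 contains the perturbation argument. Theorems \ref{genus} and \ref{tropical} are proved in sections 6 and 7.

\section{Toric Calabi-Yau cones and their real loci}

In this section we fix notation and recall standard facts, for which we refer to \cite{Lerman}, \cite{CFO} and \cite[\S7]{FHY}. Let $\eta$ be the contact form of $N$, $\xi$ the Reeb field and $\omega=\frac12d(r^2\eta)$ the K\"ahler form of the cone. Let $T$ be the $(n+1)$-dimensional torus acting on $C(N)$, with $\exp(2\pi X)=1$ for lattice vectors $X\in\ft$. The moment cone is $\{\la\cdot,\lambda_j\ra\geq0\}$ with primitive lattice vectors $\lambda_j$.

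The torus acts on $\Omega$ by a character $\chi$ with $\la\chi,\lambda_j\ra=1$ and $\la\chi,\xi\ra=n+1$. Its kernel $T_0$ is connected, and $\ft=\ft_0\oplus\bfR\xi$. We put
$$\la\mu,X\ra=\tfrac12\eta(X),\qquad X\in\ft_0 .$$
Then $\mu$ identifies $N/T$ with a slice $\Delta$ of the moment cone. The origin corresponds to a positive multiple of $\chi$, so it is an interior point. Over the $j$-th open facet the stabilizer in $T$ is the circle generated by $\lambda_j$. Hence $T_0$ acts freely over the interior and the open facets of $\Delta$. The involution $\rho_j=\exp(\pi\lambda_j)$ satisfies $\rho_j^*\Omega=-\Omega$.

Complex conjugation $\sigma$ of the toric variety preserves each $T$-orbit, and hence the K\"ahler potential $r^2/2$. So it is an anti-holomorphic isometry, and
$$\sigma t\sigma=t^{-1}\quad(t\in T),\qquad \sigma^*\eta=-\eta,\qquad\sigma^*\Omega=\overline\Omega .$$
Its fixed set $N_\bfR\subset N$ is a closed Legendrian submanifold. The closure $N_+\subset N_\bfR$ of the set of positive real points is mapped by $\mu$ homeomorphically onto $\Delta$. Near the $j$-th open facet of $N_+$ we have $N_\bfR=N_+\cup\rho_jN_+$.

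For $x\in N_\bfR$ and $X\in\ft_0$ put $A_xX=-J(X-\eta(X)\xi)(x)$. This vector is fixed by $\sigma$, so $A_x$ maps $\ft_0$ to $T_xN_\bfR$. By definition and by the moment map equation,
\begin{equation}\label{A}
X(x)=JA_xX+2\la\mu(x),X\ra\xi,\qquad d\mu|_{T_xN_\bfR}=A_x^* .
\end{equation}
The image of $A_x^*$ is the tangent space of the open face of $\Delta$ containing $\mu(x)$.

The Lagrangian angle $\theta$ of a Legendrian immersion is defined modulo $\pi$ by $\Omega|_{C(L)}=\pm e^{i\theta}\mathrm{vol}$. It vanishes on $N_\bfR$, is preserved by $T_0$ and the $\rho_j$, and changes sign under $\sigma$. The Reeb flow shifts $\theta$ by a constant. Therefore it suffices to construct Legendrians with constant angle.

We shall use the following canonical Weinstein neighborhood of a Lagrangian immersion of $X$ into a K\"ahler manifold. Identify $T^*X$ with the normal bundle, apply the normal exponential map, and correct it by Moser's method with the fiberwise homotopy operator. The resulting symplectic map has the same derivative as the exponential map along the zero section. It is compatible with holomorphic and anti-holomorphic isometries and with homotheties. The size of its domain and its derivatives are controlled by bounds on the ambient geometry and on the second fundamental form and its derivatives. Graphs of $1$-forms are always taken in this neighborhood.

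\section{Special Lagrangian submanifolds over convex polytopes}

In this section $E$ is a $d$-dimensional vector space with an inner product $G$. Using $G$ we identify $(p,y)\in E^*\times E$ with $p+iy\in\bfC^d$.

Let $u:E\to\bfR\cup\{+\infty\}$ be a proper lower semicontinuous convex function. Put
$$\cG(u)=\{(p,y)\ |\ p\in\partial u(y)\},\qquad U(w)=\min_y\Bigl(u(y)+\tfrac12|w-y|^2\Bigr).$$
We recall some convex analysis \cite{RW}. The map sending $u$ to its Moreau envelope $U$ is an order preserving bijection onto the $C^{1,1}$ functions with $0\leq D^2U\leq I$. The set $\cG(u)$ is an entire Lipschitz graph, parametrized and oriented by $w=p+y$ through $p=\nabla U(w)$. The function $u(y)=U(w)-\frac12|p|^2$ is locally Lipschitz on $\cG(u)$, with $du=\la p,dy\ra$. We write $u_k\to u$ if the envelopes converge locally uniformly. This is epi-convergence, and it implies that $\cG(u_k)\to\cG(u)$ locally uniformly and as currents.

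If $D^2U(w)=B$ has eigenvalues $b_j$, the tangent plane of $\cG(u)$ is $\bigoplus_j e^{i\theta_j}\bfR$ in a suitable orthonormal basis of $E$, where
$$\theta_j=\frac\pi4-\arctan(2b_j-1)\in\Bigl[0,\frac\pi2\Bigr].$$
The function $\Theta(B)=\sum\theta_j$ is decreasing in $B$. If $u$ is smooth, the $\theta_j$ are the arccotangents of the eigenvalues of $D^2u$. Where $\Theta=\pi/2$, the graph is calibrated by $\mathrm{Im}\,(dz_1\wedge\dots\wedge dz_d)$. For $C^{1,1}$ functions, almost everywhere and viscosity inequalities are equivalent by Jensen's lemma \cite{CIL}. Consequently
\begin{equation}\label{stable}
\text{the conditions $\Theta\leq\pi/2$ a.e.\ and $\Theta\geq\pi/2$ a.e.\ pass to limits on open sets.}
\end{equation}

Let $Q\subset E$ be a compact convex polytope of any dimension, with vertex set $V$. For $q\in V$ put $s_q(p,y)=(p,2q-y)$.

\begin{definition}
A potential for $(Q,G)$ is a convex function $u$, continuous on $Q$, equal to $+\infty$ outside $Q$ and to $0$ on $V$, such that $\Theta=\pi/2$ almost everywhere on $\cG(u)\cap\{y\notin V\}$. We denote the closure of this set by $M(u)$.

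A Lagrangian submanifold $M\subset E^*\times E$ with boundary is admissible if each boundary component lies in some $\{y=q\}$, $q\in V$, the union $M\cup s_qM$ is smooth without boundary near this component, and $\la p,dy\ra$ has a primitive $u$ on $M$ vanishing on $\partial M$.
\end{definition}

Estimates and smooth convergence for admissible submanifolds are understood locally, after reflection in the boundary, and with multiplicity one.

\begin{theorem}\label{model}
There is a unique potential $u$ for $(Q,G)$. The set $M(Q,G)=M(u)$ is a smooth admissible submanifold with Lagrangian angle $\pi/2$, and each of its components has nonempty boundary.

If $G_k\to G$ and $p_k\in E^*$ is any sequence, then after passing to a subsequence there are a face $F$ of $Q$ and $n_k\in F^\vee$ such that $p_k-n_k$ is bounded and
\begin{equation}\label{limit}
M(Q,G_k)-(n_k,0)\longrightarrow M(F,G)\quad\text{smoothly.}
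\end{equation}
\end{theorem}

Note that $M(F,G)$ is the product of the space $F^\perp\subset E^*$ of linear functions constant on $F$ with the model in the affine span of $F$. So it depends only on the restriction of $G$ to the directions of $F$. It is empty if $F$ is a vertex, and it is the flat strip $F^\perp\times F$ if $F$ is an edge. We prove the theorem after two lemmas.

\begin{lemma}\label{exist}
There is a potential $u$ with $-C|y-q|\leq u(y)\leq0$ for all $y\in Q$ and $q\in V$. The constant $C$ is locally uniform in $G$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the set of symmetric matrices $S\geq0$ with $\mathrm{tr}\,\mathrm{arccot}\,S\leq\pi/2$. Since $\mathrm{arccot}$ is convex and decreasing on $[0,\infty)$, this set is closed, convex and stable under adding nonnegative matrices. Let $\mathcal S$ be the class of finite convex functions $v$ on $E$ such that $v\leq0$ on $V$ and the Alexandrov Hessian of $v$ lies in $\mathcal F$ almost everywhere. It is closed under taking the maximum of two functions. So $u=\sup\mathcal S$ is the pointwise limit of an increasing sequence $v_j\in\mathcal S$.

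By convexity $u\leq0$ on $Q$. For large $a$, every function $a|y|^2+(\text{affine})$ which is nonpositive on $V$ belongs to $\mathcal S$. These functions show that $u=+\infty$ outside $Q$ and that $u\geq-C|y-q|$ on $Q$. A finite lower semicontinuous convex function on a polytope is continuous, so $u|_Q$ is continuous. The mollifications of $v_j$ have Hessian in $\mathcal F$ everywhere. Hence $\Theta(D^2U)\leq\pi/2$ almost everywhere by (\ref{stable}).

Suppose that $U$ is twice differentiable at $w_0=p_0+y_0$, that $y_0\notin V$, and that $B=D^2U(w_0)$ has $\Theta(B)<\pi/2$. Then $B>0$. Choose $\delta>0$ with $B-2\delta I>0$ and $\Theta(B-2\delta I)<\pi/2$. For $i=1,2$ let $P_i$ be the convex quadratic polynomial whose envelope has Hessian $B-i\delta I$ and the same $1$-jet as $U$ at $w_0$. Near $w_0$ the envelope of $P_1$ lies below $U$. Since $u(y)\geq U(w)-\frac12|w-y|^2$ for $w=y+\nabla P_1(y)$, we get $u\geq P_1$ near $y_0$. Also $P_1>P_2$ away from $y_0$, $P_2(y_0)=u(y_0)$ and $D^2P_2\in\mathcal F$.

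Take a small ball around $y_0$ which misses $V$. By compactness there are $c>0$ and $j$ with $v_j>P_2+c$ on its boundary. Replacing $v_j$ by $\max(v_j,P_2+c)$ in the ball, we get a member of $\mathcal S$ which exceeds $u$ at $y_0$. This contradiction shows that $u$ is a potential.
\end{proof}

\begin{lemma}\label{regular}
For every potential $u$, the set $M(u)$ is a smooth admissible submanifold. In a ball of fixed radius around any $z\in M(u)$, the set $M(u)\cup s_qM(u)$, where $q$ is a vertex nearest to $y(z)$, is a graph over a plane with bounds on all derivatives. The radius and the bounds depend only on $Q$ and, locally uniformly, on $G$.
\end{lemma}

\begin{proof}
Consider the integral cycle $Z=\cG(u)-(s_q)_\#\cG(u)$. The parts lying in $\{y=q\}$ cancel, and $s_q$ reverses the sign of the calibration. So $Z$ is calibrated in a ball of fixed radius around $z$, with support $M(u)\cup s_qM(u)$ there.

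We claim that the density ratio of $Z$ in $B_r(z)$ tends to $1$ as $r\to0$, uniformly in $z$, $u$ and $G$. Take sequences of these data with $r_k\to0$, and rescale by $r_k^{-1}$. The rescaled graphs subconverge to a graph $\cG$ of the same kind. Masses of calibrated cycles converge along with the cycles. By the monotonicity formula, it suffices to show that a tangent cone at infinity of the limit cycle is a plane of multiplicity one.

Suppose first that $|y(z_k)-q|/r_k\to\infty$. Since the tangent cone of $Q$ at $q$ contains no line, the mirror image disappears in the limit. The limit cycle is $\cG$. After a rotation by $\pi/4$ it is the entire special Lagrangian gradient graph of a function whose Hessian eigenvalues satisfy $|\kappa_j|\leq1$. Cones of this kind are flat by Yuan \cite{Yuan}. We recall the argument. By dimension reduction we may assume that the cone is smooth away from $0$. In terms of the second fundamental form $h$,
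$$\Delta\log\prod_j\sqrt{1+\kappa_j^2}=\sum_{i,j,l}(1+\kappa_i\kappa_j)h_{ijl}^2\geq\frac23|h|^2,$$
because $h$ is totally symmetric and $\kappa_i\kappa_j+\kappa_j\kappa_l+\kappa_l\kappa_i\geq-1$. The strong maximum principle gives $h=0$.

Otherwise we may assume that $|y(z_k)-q|/r_k$ is bounded, and we put $q=0$. A tangent cone at infinity of the limit is a nonzero calibrated cone $Z_\infty=\cG(v)-(s_0)_\#\cG(v)$, where the domain of $v$ lies in the tangent cone of $Q$. So there is a linear function $\ell$ of $y$ with $|y|\leq\ell$ on $\cG(v)$. The set $M_\infty=\cG(v)\cap\{y\neq0\}$ is the part of $Z_\infty$ where $\ell>0$, hence a cone.

Let $a$ be any linear function of $y$ and $\zeta$ a radial cutoff function. Linear functions are weakly harmonic on $Z_\infty$. The functions $\zeta a$ and $\zeta a^2/\ell$ on $M_\infty$, extended by zero, are Lipschitz on the support of $Z_\infty$. Therefore
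\begin{align*}
0&=\int_{M_\infty}\la\nabla a,\nabla(\zeta a)\ra-\la\nabla\ell,\nabla(\zeta a^2/\ell)\ra\\
&=\int_{M_\infty}\zeta\Bigl|\nabla a-\frac a\ell\nabla\ell\Bigr|^2+a\Bigl\la\nabla\zeta,\nabla a-\frac a\ell\nabla\ell\Bigr\ra .
\end{align*}
The last term vanishes by homogeneity. Hence $dy$ maps almost every tangent plane of $M_\infty$ into $\bfR y$. So only one $\theta_j$ is nonzero, it equals $\pi/2$, and the tangent plane is $y^\perp\times\bfR y$. The position vector is tangent, so $\la p,y\ra=0$. Thus $dv=\la p,dy\ra=0$ almost everywhere on $M_\infty$, and the same holds trivially on $\cG(v)\cap\{y=0\}$.

It follows that $v$ is constant on its domain $D$. Then $\cG(v)$ contains $D^\perp\times D$, on which $dy$ has rank $\dim D$. Hence $D$ is a ray, and $Z_\infty$ is the plane $D^\perp\times\bfR D$ with multiplicity one. This proves the claim.

Allard's theorem \cite{Allard} and elliptic regularity now give the estimates. At a point with $y=q$ the second case shows that the tangent plane is of the form $D^\perp\times\bfR D$. So $d\ell\neq0$ there, and $M(u)$ is locally the half $\{\ell\geq0\}$ of the support of $Z$. Finally $u$ is a primitive of $\la p,dy\ra$ which vanishes on the boundary.
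\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Let $u$ be a potential and $F$ a face. Choose an affine function $c\geq0$ on $Q$ which vanishes exactly on $F$. As $t\to\infty$, $u+tc$ converges to $u|_F$, extended by $+\infty$. So $u|_F$ is a potential for $(F,G)$ by (\ref{stable}).

Let $u'$ be another potential and $\delta>0$. Suppose that $u+\delta|y|^2-u'$ attains its maximum over $Q$ at a point $y_0$ in the relative interior of a face $F$ with $\dim F\geq1$. Restrict both functions to $F$, and choose a subgradient $p_0$ of $u_\delta=u|_F+\delta|y|^2$ at $y_0$. Up to a constant, the envelope of $u_\delta$ touches that of $u'|_F$ from below at $p_0+y_0$. Both are smooth there by Lemma \ref{regular}, so $\Theta\geq\pi/2$ for $u_\delta$ at this point. But the shear $p\mapsto p+2\delta y$ strictly decreases every nonzero $\theta_j$, so $\Theta<\pi/2$. Hence the maximum is attained at a vertex. Letting $\delta\to0$ gives $u\leq u'$, and uniqueness follows.

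Since $\cG(u)$ is connected and meets $\{y\in V\}$, each component of $M(u)$ has nonempty boundary.

For the last statement consider the affine functions $c_k=\max_Q\la p_k,\cdot\ra-\la p_k,\cdot\ra$, which are nonnegative on $Q$. We may assume that $c_k(q)$ converges in $[0,\infty]$ for each $q\in V$. Let $F$ be the smallest face containing the vertices with finite limit. The $c_k$ are bounded at the barycenter of these vertices, which is relatively interior to $F$, and hence on all of $F$. So we can change $p_k$ by a bounded amount to get $n_k$ constant on $F$. Then $\la n_k,q-q'\ra\to\infty$ for vertices $q\in F$, $q'\notin F$, and in particular $n_k\in F^\vee$ for large $k$.

Let $u_k$ be the potential for $(Q,G_k)$. By Lemma \ref{exist} and (\ref{stable}), every subsequential limit of $u_k+\la n_k,q-y\ra$ is a potential for $(F,G)$. By uniqueness the sequence converges to that potential, and Lemma \ref{regular} gives (\ref{limit}).
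\end{proof}

We record some consequences, with $G$ in a compact set. By (\ref{limit}), the intrinsic distance to the boundary is uniformly bounded on $M(Q,G)$. Also, if $|G-G'|\to0$ then the $C^l$ distance between $M(Q,G)$ and $M(Q,G')$ tends to $0$ uniformly on the whole manifold, since the two have the same limits along every sequence $p_k$.

Call a function on an admissible $M$ \emph{odd} if its odd extension across the boundary is smooth. The admissible submanifolds $C^1$-close to $M$ are exactly the graphs of small $d\varphi$ with $\varphi$ odd. Indeed, in the Weinstein neighborhood $\la p,dy\ra$ differs from the tautological $1$-form, taken with the appropriate sign, by the differential of a function extending $u$. This function is odd because $s_q$ reverses the sign of both forms. If the distance to $\partial M$ is bounded, then $\varphi$ is controlled by $d\varphi$.

\section{Legendrian submanifolds near the real locus}

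In this section we transplant admissible submanifolds to $N$. Let $K_0\subset T_0$ be a subtorus, possibly trivial, with Lie algebra $\fk$. Put
$$E=\ft_0/\fk,\qquad E^*=\fk^\perp\subset\ft_0^*,\qquad\theta_0=(\dim\fk+1)\frac\pi2 .$$
For an admissible $M\subset E^*\times E$ with primitive $u$ and for $\e>0$, define
\begin{equation}\label{Psi}
\begin{aligned}
&W=\{(x,p,y)\in N_\bfR\times E^*\times\ft_0\ |\ (p,[y])\in M,\ \mu(x)=\e p\},\\
&\Psi:W\to N,\qquad\Psi(x,p,y)=\exp(\e y-2\e^2u\,\xi)\,x .
\end{aligned}
\end{equation}
Since $N_\bfR$ is Legendrian, $\Psi^*\eta=2\e^2(\la p,dy\ra-du)=0$. Reflecting $M$ by $s_q$ changes $u$ to $-u$. So $\Psi$ continues smoothly across the boundary by the anti-holomorphic involution
$$\sigma_q=\exp(2\e q)\,\sigma ,$$
where $q$ is lifted to $\ft_0$.

\begin{proposition}\label{transplant}
Let $\e_k\to0$, $x_k\to x$ in $N_\bfR$, and $n_k\in E^*$ with $\e_k^{-1}\mu(x_k)-n_k$ convergent. Let $M_k$ be admissible submanifolds such that $M_k-(n_k,0)\to M(F,G)$ smoothly, where $\dim F\geq1$. Let $\ff\subset\ft_0$ be the preimage of the space of directions of $F$. Assume that
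\begin{enumerate}
\item $\mu(x)$ annihilates $\ff$;
\item $A_x$ is injective on $\ff$;
\item $\dim F=1$, or $G$ agrees on $\ff/\fk$ with the quotient of the metric $|A_x\cdot|^2$.
\end{enumerate}
Then, after rescaling $N$ by $\e_k^{-1}$ at $x_k$, the maps $\Psi_k$ converge smoothly on bounded sets to a Lagrangian with constant angle $\theta_0$ in an affine space parallel to $\ker\eta_x$. The limit is the product of a linear space with the model in the affine span of $F$.
\end{proposition}

\begin{proof}
Write points of $N_\bfR$ near $x_k$ as $\e_kv$ in normal coordinates. By (\ref{A}), the equation defining $W_k$ converges smoothly to $p'=p_\infty+A_x^*v$, where $p'=p-n_k$ and $p_\infty$ is constant. The limit $M(F,G)$ and its boundary are invariant under translation of $p'$ by $\ff^\perp$. By (2), $A_x^*$ maps onto $\ft_0^*/\ff^\perp$. So the limit equation is transverse, and on bounded sets $W_k$ is a manifold which converges smoothly.

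Let $q$ be a vertex of $F$, approximated by the corresponding boundary value $q_k$ of $y$ on $M_k$. The function $u-\la n_k,y-q_k\ra$ has differential $\la p',dy\ra$. It vanishes on the boundary component $\{y=q_k\}$, and every component of the limit has such a boundary component for some $q$. So this function is locally bounded there with all derivatives. Since $\e_kn_k\to\mu(x)$, (1) shows that $\e_ku\to0$ smoothly.

By (\ref{A}) and (1), the rescaled maps therefore converge to $v+JA_xy$ plus a constant. Write
$$T_xN_\bfR=A_x\fk\oplus E_F\oplus(A_x\ff)^\perp,$$
where $E_F$ is the orthogonal complement of $A_x\fk$ in $A_x\ff$. By (3), the limit is a translate of the product of $JA_x\fk$, the model for $F$ in $E_F\otimes\bfC$, and $(A_x\ff)^\perp$. The angles of the three factors are $\frac\pi2\dim\fk$, $\frac\pi2$ and $0$.
\end{proof}

\section{Perturbation to special Legendrian submanifolds}

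In this section we correct the Lagrangian angle. The linearized operator is the one which governs infinitesimal deformations of special Lagrangian cones in \cite[\S8]{FHY}.

\begin{proposition}\label{perturb}
Let $\e_k\to0$ and $\theta_0\in\frac\pi2\bfZ$. Let $\Gamma_k$ be closed subgroups of $T_0\rtimes\la\sigma\ra$ acting on closed manifolds $L_k$, and let $L_k\to N$ be equivariant Legendrian immersions. Suppose that, for the metrics rescaled by $\e_k^{-2}$,
\begin{enumerate}
\item[(a)] the second fundamental forms and their derivatives are uniformly bounded;
\item[(b)] the Lagrangian angles tend to $\theta_0$ modulo $\pi$ in $C^1$;
\item[(c)] every point of $L_k$ is within uniformly bounded intrinsic distance of a point fixed by an anti-holomorphic element of $\Gamma_k$.
\end{enumerate}
Then for large $k$ there are equivariant Legendrian immersions $L_k\to N$ with constant angle $\theta_0$, whose rescaled $C^1$ distance from the given ones tends to $0$.
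\end{proposition}

\begin{proof}
All norms refer to the rescaled metrics. Let $C^{l,\alpha}_-$ be the space of $C^{l,\alpha}$ functions on $L_k$ which are invariant under the holomorphic elements of $\Gamma_k$ and change sign under the others.

For small $\varphi\in C^{2,\alpha}_-$, the graph of $d(r^2\varphi)$ over $C(L_k)$, in the Weinstein neighborhood for the rescaled cone, is an equivariant immersed Lagrangian cone. Write its angle as $\theta_0+\vartheta_k(\varphi)$ with $|\vartheta_k(\varphi)|<\pi/4$. Since $-\theta_0\equiv\theta_0$ modulo $\pi$, we have $\vartheta_k(\varphi)\in C^{0,\alpha}_-$. By (a), $\vartheta_k(\varphi)$ is a function of the $2$-jet of $\varphi$ with uniformly bounded derivatives. The variation of the Lagrangian angle along $J\nabla f$ is $\Delta f$. Hence
$$\vartheta_k(\varphi)=\vartheta_k(0)+P_k\varphi+R_k(\varphi),\qquad P_k=\Delta+2(n+1)\e_k^2,$$
where $\Delta=\mathrm{div}\,\nabla$ on $L_k$, $R_k(0)=0$, and on a ball of fixed radius
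$$\|R_k(\varphi)-R_k(\varphi')\|_{0,\alpha}\leq C(\|\varphi\|_{2,\alpha}+\|\varphi'\|_{2,\alpha})\|\varphi-\varphi'\|_{2,\alpha}.$$

We claim that $\sup|\varphi|\leq C\sup|P_k\varphi|$ on $C^{2,\alpha}_-$ for large $k$. Otherwise there are, along a subsequence, $\varphi_k$ and $z_k$ with $\varphi_k(z_k)=\sup|\varphi_k|=1$ and $\Delta\varphi_k\to0$ uniformly. By (a) the manifolds $L_k$ have uniformly bounded geometry. The Harnack inequality for $1-\varphi_k\geq0$ shows that $\varphi_k\to1$ on balls of any fixed radius around $z_k$. But by (c), $\varphi_k$ has a zero in such a ball. This proves the claim.

Since $P_k$ is self-adjoint and commutes with $\Gamma_k$, the Schauder estimates show that $P_k:C^{2,\alpha}_-\to C^{0,\alpha}_-$ has a uniformly bounded inverse. By (b), $\|\vartheta_k(0)\|_{0,\alpha}\to0$. The contraction principle gives a solution of $\vartheta_k(\varphi)=0$ with $\|\varphi\|_{2,\alpha}\to0$. It is smooth by elliptic regularity, and the link of the corresponding cone is the required immersion.
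\end{proof}

Suppose that along every sequence of points of $L_k$ a subsequence is described, up to reflections and torus translations preserving the angle and $\Gamma_k$, by Proposition \ref{transplant}, and that the reflections $\sigma_q$ belong to $\Gamma_k$. Then (a), (b) and (c) hold. For (c) we use that every component of $M(F,G)$ has nonempty boundary.

\section{Embedded links of large genus}

This section contains the proof of Theorem \ref{genus}. We join two covers of a pair of pants along three toric ends. The degree of the cover is prescribed by the following lemma.

\begin{lemma}\label{lattice}
For every $m\geq1$ there is a sublattice of index $m$ in $\bfZ^2$ whose nonzero vectors have length greater than $\sqrt m/2$.
\end{lemma}

\begin{proof}
Consider the lattices $\{(a,b)\ |\ b\equiv ca \bmod m\}$ for $c\in\bfZ/m$. Fix $a$ with $1\leq a\leq\sqrt m/2$, and put $e=\gcd(a,m)$. There are at most $3\sqrt m/(2e)$ multiples $b$ of $e$ with $|b|\leq\sqrt m/2$, and for each of them $(a,b)$ lies in $e$ of the lattices. Vectors with $a=0$ have length at least $m$. So at most $3m/4$ values of $c$ fail.
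\end{proof}

\begin{proof}[Proof of Theorem \ref{genus}]
It suffices to show that every sequence $g_k\to\infty$ has a subsequence along which the conclusion holds. Put $\e_k=(g_k-1)^{-1/2}$.

\emph{Step 1. Choice of three weights.} Take a rational line in $\ft_0^*$ which meets $\partial\Delta$ in two open facets, say those with normals $\lambda_1$ and $\lambda_2$. Let $\Pi$ be a rational plane containing it. There is an open convex sector $S\subset\Pi$ such that all rays in $S$ meet the first open facet and all rays in $-S$ meet the second. Let $K_0$ be the $(n-2)$-dimensional subtorus with $\fk^\perp=\Pi$.

By Lemma \ref{lattice}, the lattice of weights in $\Pi$ has sublattices $\Lambda_k$ of index $g_k-1$ such that $\e_k\Lambda_k$ subconverges to a lattice. The limit has a basis contained in $S$. Indeed, take a primitive vector in $S$ and add a large multiple of it to a complementary vector. So $\Lambda_k$ has a basis $e_1,e_2$ such that $\e_ke_1$ and $\e_ke_2$ converge to independent vectors of $S$.

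At least one of $e_1+e_2$, $2e_1+e_2$ and $e_1+2e_2$ is even on $\lambda_1-\lambda_2\in\ft_0$. Thus, taking for $(\nu_1,\nu_2)$ one of $(e_1,e_2)$, $(e_1,e_1+e_2)$ and $(e_1+e_2,e_2)$, and putting $\nu_3=-\nu_1-\nu_2$, we may assume that $\la\nu_3,\lambda_1-\lambda_2\ra$ is even. We regard the $\nu_a$ also as characters of $T_0$. Then
\begin{equation}\label{parity}
\nu_3(\rho_1\rho_2)=1 .
\end{equation}
Along a subsequence the $\e_k\nu_a$ converge. The homomorphism $(\nu_1,\nu_2):T_0\to T^2$ is onto. Its kernel $K_k$ has identity component $K_0$ and has $g_k-1$ components.

\emph{Step 2. The pair of pants.} Define a triangle $Q_k\subset E=\ft_0/\fk$ by
$$\la\nu_1,\e_ky\ra\leq\pi,\qquad\la\nu_2,\e_ky\ra\leq\pi,\qquad\la\nu_3,\e_ky\ra\leq-\pi .$$
The normal cones of its edges are the rays $\bfR_{\geq0}\nu_a$, and $Q_k$ converges to a triangle $Q$. Let $G$ be the quotient of $|A_{x_0}\cdot|^2$, where $x_0\in N_+$ and $\mu(x_0)=0$.

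For each vertex $q$ of $Q$, the closed convex set $\partial u(q)$ is contained in $q^\vee$ and contains a translate of it. So in the coordinate $w$, $M(Q,G)$ is the plane with the interiors of three disjoint unbounded convex sets removed, none of which contains a line. It is a disc with three boundary lines.

By (\ref{limit}), outside a compact set $M(Q,G)$ is the graph of $d\varphi$ over three flat half-strips, where $\varphi$ is odd and tends to $0$ at infinity with all derivatives. Cut $\varphi$ off between $|p|=\e_k^{-1/2}$ and $|p|=\e_k^{-1/2}+1$. Then apply the cotangent lift of an affine map, converging to the identity, which takes $Q$ to $Q_k$. We obtain an admissible surface $M_k$ whose ends are exactly flat strips over the rays $\bfR_{\geq0}\nu_a$.

The map $y\mapsto(\nu_1,\nu_2)(\exp\e_ky)$ sends $Q_k$ onto the triangle in $T^2$ with vertices $(\pi,0)$, $(0,\pi)$ and $(\pi,\pi)$. This triangle meets its negative only at the vertices. Hence the image of $M_k$ and its reflection form an embedded pair of pants $P_k\subset\Pi\times T^2$, with a tubular neighborhood of uniform size. The function $u$ extends to $P_k$ as an odd function. The ends of $P_k$ lie in the cylinders $\bfR_{\geq0}\nu_a\times\{\nu_a=-1\}$. In particular $\pi_1(P_k)\to\pi_1(T^2)$ is onto.

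\emph{Step 3. Closing the ends.} Put
$$L_k^+=\{\exp(-2\e_k^2u\,\xi)\,tx\ |\ x\in N_+,\ t\in T_0,\ (\e_k^{-1}\mu(x),(\nu_1,\nu_2)(t))\in P_k\},$$
and $L_k=L_k^+\cup\rho_1L_k^+$. Near $\partial\Delta$ the set $L_k^+$ coincides with the union of the three sets
$$Y_a=\{tx\ |\ \nu_a(t)=-1,\ x\in N_+,\ \mu(x)\in\bfR_{\geq0}\nu_a\}.$$
A ray from $0$ which meets the $j$-th open facet is transverse to it. So its lift to $N_+$ and the image of this lift under $\rho_j$ form a smooth arc in $N_\bfR$. As $T_0$ acts freely there and $\rho_j\notin T_0$, the product of $T_0$ with this arc is embedded in $N$. Therefore $Y_1\cup\rho_1Y_1$, $Y_2\cup\rho_1Y_2$ and $Y_3\cup\rho_2Y_3$ are smooth along the facets. By (\ref{parity}), $\rho_2Y_3=\rho_1Y_3$. Hence $L_k$ is a closed smooth Legendrian, invariant under $\Gamma_k=K_k\rtimes\la\sigma\ra$ and under $\rho_1$.

Locally $L_k$ consists of $\Gamma_k$-translates of the map (\ref{Psi}). We check that Proposition \ref{transplant} applies along every sequence of points, after passing to a subsequence. If $p$ stays bounded, we take $F=Q$ and use the choice of $G$. Otherwise $F$ is an edge, and $\ff^\perp$ is the line spanned by $\lim\e_k\nu_a$. This line contains $\mu(x)$ and is transverse to the face of $\Delta$ through $\mu(x)$, which gives conditions (1) and (2). So Proposition \ref{perturb} applies.

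\emph{Step 4. Embeddedness.} Over the interior of $\Delta$ we use $\mu$ and the $T$-action as coordinates. The character $\chi$ is close to $1$ on $L_k^+$ and close to $-1$ on $\rho_1L_k^+$, so these sets are disjoint there. Each of them is a graph, in the Reeb direction, over the preimage of $P_k$ in $\Pi\times T_0$. Near the facets $L_k$ is the product of $\{\nu_a=-1\}$ with the arc above, and these arcs converge smoothly.

Since the $\e_k\nu_a$ converge to nonzero limits and $P_k$ has a uniform tubular neighborhood, these descriptions show the following. The submanifold $L_k$ is embedded, and points of $L_k$ at distance $o(\e_k)$ in $N$ are at distance $o(\e_k)$ in $L_k$. Hence the perturbation given by Proposition \ref{perturb} is an embedding for large $k$.

\emph{Step 5. Topology.} The group $K_k$ acts freely on $L_k$, and $L_k/K_k$ is the union of two pairs of pants. The manifold $L_k$ is connected because $\pi_1(P_k)\to\pi_1(T^2)$ is onto. It is oriented by $\mathrm{Re}(e^{-i\theta_0}\Omega)$. So $L_k/K_0$ is a closed connected orientable surface of Euler characteristic $-2(g_k-1)$, and $L_k$ is a principal $K_0$-bundle over $\Sigma_{g_k}$.

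The map $\rho_1$ commutes with $K_0$, so it preserves the Euler class of this bundle. Since $\rho_1^*\Omega=-\Omega$, it reverses the orientation of $L_k$, and hence that of the base. Thus the Euler class vanishes, and $L_k\cong\Sigma_{g_k}\times T^{n-2}$.
\end{proof}

Recall from \cite{FHY} that a self-shrinker in $C(N)$ is an immersion whose mean curvature vector is a negative constant times the normal part of $r\,\partial/\partial r$.

\begin{corollary}\label{shrinker}
If the Reeb flow of $N$ is periodic, then for every $g\geq g_0$ there is a Lagrangian self-shrinking immersion $\Sigma_g\times T^{n-1}\to C(N)$.
\end{corollary}

\begin{proof}
Sweep out the link $L$ of Theorem \ref{genus} by the Reeb flow. This gives an immersion $L\times S^1\to\{r=1\}$ which is Lagrangian in $C(N)$. It is minimal in $N$, because $L$ is minimal and $\xi$ is a unit Killing field normal to $L$. So its mean curvature vector in $C(N)$ is $-(n+1)\,r\,\partial/\partial r$.
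\end{proof}

\section{Links over tropical hypersurfaces}

In this section we prove Theorem \ref{tropical}. We take $\fk=0$ and $E=\ft_0$. When $n\geq3$ the model is curved along unbounded cones of $\Trop(Q)$, so it has to follow the variation of the metric over $\Delta$.

\begin{lemma}\label{patch}
Let $m\mapsto G_m$ be a uniformly continuous map from $E^*$ to a compact convex set $\mathcal K$ of inner products. For small $\e$ there are admissible submanifolds $M_\e$ with the following property. For all $R$ and $l$, the $C^l$ distance between $M_\e$ and $M(Q,G_{\e p_0})$ over $\{|p-p_0|\leq R\}$ tends to $0$ as $\e\to0$, uniformly in $p_0$.
\end{lemma}

\begin{proof}
The statement is trivial for a constant family. We show that there is $\delta>0$, depending only on $Q$ and $\mathcal K$, such that if it holds for $G_m$ and $\sup_m|G_m'-G_m|<\delta$, then it holds for $G_m'$. Finitely many steps along a linear homotopy then prove the lemma.

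We use a fixed Euclidean metric for Weinstein neighborhoods. For small $\e$, the size of that of $M_\e$ is bounded below in terms of $Q$ and $\mathcal K$, by Lemma \ref{regular}. Take a partition of unity $\zeta_i(p)$ consisting of translates of one function by the points $p_i$ of a lattice. By the remarks after the proof of Theorem \ref{model}, we can choose $\delta$ so that, over a fixed neighborhood of the support of $\zeta_i$, $M(Q,G'_{\e p_i})$ is the graph of a small $d\varphi_i$ over $M_\e$ with $\varphi_i$ odd. Here $\varphi_i$ is determined, including its constant, by the primitives $u$.

If $|p_i-p_j|$ is bounded, then $|G'_{\e p_i}-G'_{\e p_j}|\to0$ uniformly. Hence $\varphi_i-\varphi_j\to0$ on overlaps, uniformly and with all derivatives. The graph of $d(\sum\zeta_i\varphi_i)$ is admissible and has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tropical}]
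The semidefinite form $|A_x\cdot|^2$ depends only on $m=\mu(x)$, and does so continuously. We first find a continuous family of inner products $G_m$, $m\in\Delta$, which agrees with this form on the directions of $F$ whenever $m\in F^\vee$.

Given $m_0\in\Delta$, let $F_0$ be the largest face with $m_0\in F_0^\vee$. By general position and the description of the image of $A_x^*$, the form is positive definite on the directions of $F_0$. Points near $m_0$ lie in $F^\vee$ only for faces $F\subset F_0$. So near $m_0$ it suffices to add a fixed semidefinite form whose kernel is the space of directions of $F_0$. A partition of unity gives $G_m$. We extend it to $\ft_0^*$ by the nearest point projection to $\Delta$.

Put $\e_k=2\pi/k$, and define $W_k$ and $\Psi_k$ by (\ref{Psi}) from the submanifold $M_{\e_k}$ of Lemma \ref{patch}. Take any sequence $(x_k,p_k,y_k)\in W_k$ with $x_k\to x$. By Lemma \ref{patch} and Theorem \ref{model}, along a subsequence
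$$M_{\e_k}-(n_k,0)\to M(F,G_{\mu(x)}),$$
where $n_k\in F^\vee$ and $p_k-n_k$ converges. The limit is nonempty, so $\dim F\geq1$. Moreover
\begin{equation}\label{inside}
\mu(x)=\lim\e_kn_k\in F^\vee\subset\Trop(Q).
\end{equation}
Thus all the assumptions of Proposition \ref{transplant} hold. In particular, for large $k$, $W_k$ is a compact manifold with boundary and $\Psi_k$ is a Legendrian immersion.

The model $M(Q,G_0)$ is connected. Indeed, in the coordinate $w$ its interior is the complement of the disjoint closed convex sets $q+\partial u(q)$. None of them contains a line, so none separates $\bfR^n$, and hence their union does not separate $\bfR^n$. Let $W_k'$ be the component of $W_k$ which approximates this model at the point $x_0\in N_+$ with $\mu(x_0)=0$. It has boundary points with $y=q$ for every $q\in V$.

Let $\Gamma_k$ be the group generated by the $\sigma_q$, $q\in V$. The subgroup $\Gamma_k\cap T_0$ is generated by the elements $\exp(2\e_k(q-q'))$. Since $Q$ is rational and $n$-dimensional, this subgroup is finite, has order at least $c'k^n$, and becomes dense in $T_0$. Let $L_k$ be obtained from $\Gamma_k\times W_k'$ by identifying $(\gamma,z)$ with $(\gamma\sigma_q,z)$ for the boundary points $z$ with $y=q$. It is a closed connected manifold, and $(\gamma,z)\mapsto\gamma\Psi_k(z)$ is a smooth equivariant Legendrian immersion. Proposition \ref{perturb} makes its angle constant. Composing with the Reeb flow, which does not affect (1), (2) or (3), we get $f_k$.

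We prove (1). One inclusion is (\ref{inside}). Conversely let $F$ be an edge of $Q$ and $\nu$ a relative interior point of $F^\vee$. By (\ref{limit}) and Lemma \ref{patch}, there is $t_0$ such that for large $k$ and all $t\geq t_0$, $M_{\e_k}$ is close to the strip $F^\perp\times F$ near $p=t\nu$. So $M_{\e_k}$ contains a path which starts in a bounded part of the central model and follows the ray $\bfR_{\geq0}\nu$ at bounded distance. It lifts to $W_k'$, with $x\in N_+$, as long as $\e_kp\in\Delta$. Such rays are dense in $\Trop(Q)$, and (1) follows.

For (2), consider the graph with a vertex for each copy of $W'_k$ and an edge for each connected hypersurface along which two copies are glued. It is connected, and each vertex has valence at least $|V|\geq3$. The group $\pi_1(L_k)$ surjects onto its fundamental group. Hence $b_1(L_k)\geq|\Gamma_k|/2$.

Finally suppose that (3) fails for infinitely many $k$. Holomorphic Killing fields of the cone form a finite dimensional space, so we obtain such fields $X_k$, tangent to the $k$-th link, which subconverge to some $X\neq0$. Rescale at $\gamma_kx_0$, where $\gamma_k\in\Gamma_k\cap T_0$ converges to an arbitrary $t\in T_0$. We find that $X(tx_0)$ gives a constant vector $(p,y)$ which is everywhere tangent to $M(Q,G_0)$. By (\ref{limit}) it is tangent to $F^\perp\times F$ for every edge $F$. The edge directions span $\ft_0$ and $n\geq2$, so $p=0$ and $y=0$. Thus $X$ vanishes on the Lagrangian cone over the orbit $T_0x_0$. Being holomorphic, it vanishes identically. This contradiction proves (3).
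\end{proof}

\end{document}
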